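\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[colorlinks,citecolor=teal,linkcolor=teal,urlcolor=teal]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ms}{SS}

\title{TIGHT CONTACT MANIFOLDS WITH OVERTWISTED LEGENDRIAN SURGERIES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
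We show that Legendrian surgery does not preserve tightness in any dimension $2n-1\geq 5$, in contrast with Wand's theorem in dimension three. The examples are $(n-2)$-connected and have vanishing contact homology. Their tightness comes from a new criterion: contact $(+1)$-surgery on a Legendrian link in a cosphere bundle is tight whenever the link carries \textit{virtual discs}. These are twisted sheaves with the same morphisms as a collection of disjoint Lagrangian discs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper introduces \textit{virtual discs} for Legendrian links in cosphere bundles (Definition~\ref{def:virtual}). If a link of spheres bounds disjoint exact Lagrangian discs, then contact $(+1)$-surgery on it is fillable, because the discs can be cut out of the filling \cite{CET}. A virtual disc is a sheaf that imitates such a disc. It need not come from any Lagrangian, but it still prevents the surgery from being overtwisted in the sense of Borman, Eliashberg and Murphy \cite{BEM}.

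\begin{theorem}\label{thm:criterion}
Let $M$ be a closed connected manifold of dimension $n\geq 3$, and let $\Lambda\subset S^*M$ be a link of Legendrian spheres which admits a system of virtual discs. Then contact $(+1)$-surgery on $\Lambda$ is tight.
\end{theorem}

We apply this to the question of how much rigidity survives a Weinstein handle attachment. Constructions of Stein domains with exotic contact boundaries depend on positive answers to that question. O.~Lazarev \cite{Laz1}, building on work of M.-L.~Yau, proved that asymptotic dynamical convexity survives subcritical and flexible surgery, with an extra hypothesis in index two. M.~Zhao \cite{Zhao} used this to distinguish the boundaries of almost symplectomorphic Stein domains by idempotents in symplectic homology. The most basic form of rigidity is tightness itself. In dimension three it is preserved by connected sums, by V.~Colin \cite{Col}, and by Legendrian surgery, by A.~Wand \cite{Wand}. To our knowledge, the analogue of Wand's theorem has been open in every higher dimension. We show that it always fails.

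\begin{theorem}\label{thm:main}
For every $n\geq 3$ there are a closed, $(n-2)$-connected, tight contact manifold $Y$ of dimension $2n-1$ and a Legendrian sphere $S\subset Y$ such that Legendrian surgery on $S$ is overtwisted.
\end{theorem}

As far as Weinstein cobordisms out of it are concerned, the tight manifold $Y$ therefore behaves like an overtwisted one. Recall that an \textit{almost Weinstein domain} is a compact almost complex $2n$-manifold built from handles of index at most $n$.

\begin{corollary}\label{cor:main}
The tight contact manifold $Y$ has the following properties.
\begin{itemize}
\item[(1)] Its contact homology vanishes, and it has no strong filling.
\item[(2)] There is a Weinstein cobordism from $Y$ to every closed connected contact manifold of dimension $2n-1$ whose almost contact structure bounds an almost Weinstein domain.
\end{itemize}
\end{corollary}

\begin{remark}
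Tightness in high dimensions is usually proved by a filling or by nonvanishing of contact homology, as in \cite{MNW,BGMZ,AZ}. By Corollary~\ref{cor:main}, neither a strong filling nor contact homology can detect the tightness of $Y$. For $n\geq4$ we have $\pi_1(Y)=H_2(Y)=0$, so passing to covers, weak fillings or group ring coefficients does not help. In dimension three, a tight contact manifold with vanishing contact homology was found by R.~Avdek \cite{Avd}. For results on the vanishing of holomorphic curve invariants after $(+1)$-surgery, see \cite{Zhou,ALZ}.
\end{remark}

\begin{remark}
The closest precedent is the work of E.~Murphy and K.~Siegel \cite{MS}. They found Weinstein domains which become flexible after handle attachments, although twisted symplectic cohomology shows that they are not flexible. The idea of using a twisting that fails to extend over a handle is theirs. Handle slides in fronts are due to Ding and Geiges \cite{DG} and to Casals and Murphy \cite{CM}. Our definition of admissibility in Section~\ref{sec:virtual} is modelled on the fact that cutting out a Lagrangian disc localizes the wrapped Fukaya category \cite{GPS,LS}. What is new here is that this localization gives an invariant of Legendrians in the surgered manifold even when the disc does not exist. We do not know whether connected sums or other subcritical surgeries preserve tightness in high dimensions.
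\end{remark}

\subsection{Sketch of the proof}

Put $m=n-1$ and $N=S^m\times[-1,1]$. The Weinstein domain $T^*N$ is subcritical, with boundary $S^m\times S^{m+1}$. Let $\Lambda_c\subset\p T^*N$ be the Legendrian sphere whose front consists of two parallel copies of $S^m\times\{0\}$ joined at one cone point. Let $S$ be the upward conormal of $S^m\times\{1/2\}$. Theorem~\ref{thm:main} rests on the following statement.

\begin{theorem}\label{thm:technical}
For every $m\geq 2$:
\begin{itemize}
\item[(a)] contact $(+1)$-surgery on $\Lambda_c\subset \p T^*N$ is tight;
\item[(b)] Legendrian surgery on $S\subset\p T^*N$ gives the standard contact sphere, in which $\Lambda_c$ is loose.
\end{itemize}
\end{theorem}

The constant sheaf on the region between the two sheets of $\Lambda_c$ has too much microsupport at the cone point. The excess is measured by the cohomology of a small sphere $S^{m-1}$ around that point. We twist the category of sheaves over $S^m$ so that this cohomology vanishes. The sheaf then becomes a virtual disc, which gives (a) in Section~\ref{sec:cone}. Part (b) is a single Reidemeister move, carried out in Section~\ref{sec:loose}.

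We need the following criteria of Casals, Murphy and Presas.

\begin{theorem}[Theorem 1.1 of \cite{CMP}]\label{thm:CMP}
For a contact manifold of dimension at least five, the following are equivalent: it is overtwisted; its standard Legendrian unknot is loose; it is obtained by contact $(+1)$-surgery on a loose Legendrian sphere.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y$ be the result of $(+1)$-surgery on $\Lambda_c$. It is tight by Theorem~\ref{thm:technical}(a). It is $(m-1)$-connected, being obtained from $S^m\times S^{m+1}$ by surgery on an $m$-sphere. The sphere $S$ is disjoint from $\Lambda_c$, so it lies in $Y$ and the two surgeries commute. By Theorem~\ref{thm:technical}(b), Legendrian surgery on $S\subset Y$ gives the same manifold $Y'$ as $(+1)$-surgery on a loose sphere in the standard $S^{2n-1}$. So $Y'$ is overtwisted by Theorem~\ref{thm:CMP}.
\end{proof}

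\begin{proof}[Proof of Corollary~\ref{cor:main}]
The contact homology of $Y'$ vanishes \cite{BvK,CMP}, and the surgery cobordism induces a unital map from it to the contact homology of $Y$ \cite{Par}. A strong filling of $Y$ would extend to one of $Y'$, which is impossible \cite{BEM,SSZ}. This proves (1).

Let $Z$ be as in (2). One handle leads from $Y'$ to $S^{2n-1}$, and an almost Weinstein filling of $Z$ minus a ball leads from $S^{2n-1}$ to $Z$. So there is an almost complex cobordism from $Y'$ to $Z$ with handles of index at most $n$. Since $Y'$ is overtwisted and $n\geq3$, it carries a Weinstein structure inducing the given contact structures on both ends \cite[Section 6]{CMP}. Now precompose with the surgery cobordism from $Y$ to $Y'$.
\end{proof}

\section{Background}\label{sec:background}

\subsection{Conventions and notation}

Throughout, $n=m+1\geq3$. Contact structures are cooriented, and \textit{tight} means not overtwisted. The jet space $J^1(Q)$ has the contact form $dz-y\,dx$, and the \textit{graph} of a function $f$ is the Legendrian $j^1f$.

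The \textit{front} of a Legendrian in $S^*M$ is its image in $M$. Local coordinates $(x,z)\in\R^m\times\R$ on $M$ identify the set of covectors $dz-y\,dx$ with an open subset of $J^1(\R^m)$. We call this a \textit{front chart}. A \textit{box} is a subset $B=B^m\times(-1,1)$ of such a coordinate patch, where $B^m$ is an open round ball. The image of $K\subset S^*M$ under the antipodal map is denoted $K^a$.

\subsection{Loose Legendrians}

A connected Legendrian \textit{has a fish} if, over some open set of a front chart, it is the product of an open subset of $\R^{m-1}$ with the plane front formed by two strands that leave a cusp and then cross once. We use three standard facts \cite{Mur,CE}.
\begin{itemize}
\item A Legendrian with a fish is loose. The size condition in Murphy's definition is automatic here, because the momenta of the factor $\R^{m-1}$ are unbounded in a front chart.
\item Formally isotopic loose Legendrians are Legendrian isotopic.
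\item The standard unknot is formally isotopic, inside a front chart, to a Legendrian with a fish. One pushes a sheet through its neighbour, next to the cusp edge, over a domain of Euler characteristic zero.
\end{itemize}

\subsection{Contact surgery}\label{ss:surgery}

The model for a critical Weinstein handle is $\R^n_q\times\R^n_p$ with the Liouville form $2q\,dp+p\,dq$, whose Liouville field is $2q\p_q-p\p_p$. The lower boundary lies in $\{|p|=1\}$ and contains the attaching sphere $A=\{q=0\}$. The upper boundary lies in $\{|q|=1\}$ and contains the belt sphere $\Lambda=\{p=0\}$. The upper boundary is a standard neighbourhood $J^1(\Lambda)$, with
\begin{equation}\label{eq:upper}
x=q,\qquad y=p|_{T\Lambda},\qquad z=2\,q\cdot p .
\end{equation}
Passing from the lower contact manifold to the upper one is \textit{Legendrian surgery} on $A$. The reverse passage is \textit{contact $(+1)$-surgery} on $\Lambda$. It depends on a parametrization of $\Lambda$, and our results hold for every choice. The Liouville flow identifies the complement of $A$ with the complement of $\Lambda$. Near $A$ this contactomorphism is
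\begin{equation}\label{eq:flow}
(q,p)\longmapsto\big(q/|q|,\ |q|^{1/2}p\big).
\end{equation}

\subsection{Sheaves}

Let $R=\mathbb F_4[u^{\pm1}]$, with $u$ of degree one and zero differential. This is a commutative differential graded algebra, and every $R$-module is a direct sum of copies of $R$. Our sheaves take values in the stable $\infty$-category of $R$-modules, and all functors, including $\Hom$, are derived. We use the microlocal sheaf theory of \cite{KS}. For its extension to such coefficients, see \cite{RS,JT,NS,Kuo}.

For a locally closed set $Z$ and an $R$-module $W$, let $W_Z$ be the constant sheaf on $Z$ extended by zero. We write $\ms(F)\subset S^*M$ for the microsupport of $F$ away from the zero section. With our signs, $\ms(R_{\{z\geq f\}})$ is the graph of $f$. We say that $F$ is \textit{simple} if its stalks have finite rank, $\ms(F)$ is a smooth Legendrian, and its microstalks have rank one.

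Let $B$ be a box and let $g\colon B^m\to(-1,1)$ be continuous. Since $B$ and $\{z<g\}$ are contractible,
\begin{equation}\label{eq:halfspace}
\Hom_B(R_{\{z\geq g\}},W_B)=0 .
\end{equation}
If $g\leq f$, and $g=f$ outside a compact subset of $B^m$, then $R_{\{g\leq z<f\}}$ has compact support in $B$. It is the fibre of $R_{\{z\geq g\}}\to R_{\{z\geq f\}}$, so
\begin{equation}\label{eq:lens}
\Hom(R_{\{g\leq z<f\}},W_B)=0 .
\end{equation}

Suppose that $F$ is simple and that its microsupport over $B$ is the graph of $f$. Then $F|_B$ is the fibre of a morphism $W_B\to R_{\{z\geq f\}}[1]$ induced by a map $W\to R[1]$. In particular there is an exact triangle
\begin{equation}\label{eq:local}
R_{\{z\geq f\}}\to F|_B\to W_B .
\end{equation}
For $g$ as above, we can replace $f$ by $g$ in this description of $F|_B$ and leave $F$ unchanged elsewhere. This gives a sheaf $F_g$ on $M$ and an exact triangle
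\begin{equation}\label{eq:lower}
R_{\{g\leq z<f\}}\to F_g\to F .
\end{equation}

\subsection{Twisted sheaves}\label{ss:twisted}

A \textit{twisting} of a closed manifold $M$ is an open cover $M=M_0\cup M_1$ together with a rank one local system $\cL$ of $R$-modules on $M_0\cap M_1$. A \textit{twisted sheaf} consists of sheaves $F_0$ on $M_0$ and $F_1$ on $M_1$ and an isomorphism $F_1\cong F_0\otimes\cL$ on the overlap. Twisted sheaves form a stable $\infty$-category.

Locally they are ordinary sheaves. So microsupports and simplicity make sense, and the previous subsection applies in every small box. The sheaf $\mathcal{H}om(F,G)$ between two twisted sheaves is untwisted. The Verdier dual $\DD F$ is twisted by $\cL^{-1}$. We use three global facts.

\begin{itemize}
\item[(S1)] \textit{Transport} \cite{GKS}. A contact isotopy $\phi_t$ of $S^*M$ induces autoequivalences $F\mapsto F^t$ with $\ms(F^t)=\phi_t(\ms(F))$, and these preserve simplicity. If the isotopy is supported away from $\ms(F)$, then $F^t\cong F$.

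\item[(S2)] \textit{Push-off} \cite{Gui,Kuo}. Let $D$ be simple, and let $D^{-\eps}$ be its transport by the Reeb flow for a small negative time $-\eps$. There is a continuation morphism $\kappa\colon D^{-\eps}\to D$, and composition with $\kappa$ is an isomorphism $\Hom(D,D)\to\Hom(D^{-\eps},D)$. Over a box in which the fronts are $\{z=0\}$ and $\{z=-\eps\}$, the morphism $\kappa$ is induced by the restriction $R_{\{z\geq-\eps\}}\to R_{\{z\geq0\}}$.

\item[(S3)] \textit{Duality}. Let $F$ and $G$ be simple, with real analytic microsupports. Then $\DD F$ is simple, $\ms(\DD F)=\ms(F)^a$, and $\Hom(\DD F,\DD G)=\Hom(G,F)$. If $\ms(F)\cap\ms(G)=\emptyset$, then $\Hom(F,G)=0$ if and only if $\Hom(G,F)=0$.
\end{itemize}

The twisting does not affect the proofs. For (S1), the kernel of \cite{GKS} for a short time is supported near the diagonal of $M\times M$. There the two pullbacks of the twisting are canonically identified, so the kernel acts on twisted sheaves. A general isotopy is a composite of short ones. Statement (S2) is the microlocal Morse lemma applied to an untwisted $\mathcal{H}om$ sheaf on $M\times\R$.

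For the last claim of (S3), put $F^\vee=\mathcal{H}om(F,R_M)$. Since the microsupports are disjoint, the natural map $F^\vee\otimes G\to\mathcal{H}om(F,G)$ is an isomorphism. This is a local statement \cite[Proposition 5.4.14]{KS}. In characteristic two the dualizing sheaf is $R_M[n]$. Verdier duality now shows that $\Hom(G,F)[n]$ is the $R$-linear dual of $\Gamma(M;F^\vee\otimes G)=\Hom(F,G)$.

\section{Virtual discs and admissible Legendrians}\label{sec:virtual}

\begin{defn}\label{def:virtual}
Let $\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_r\subset S^*M$ be a link of Legendrian spheres. A \textit{system of virtual discs} for $\Lambda$ is a twisting of $M$ together with simple twisted sheaves $D_1,\dots,D_r$ such that
\[
\ms(D_i)=\Lambda_i,\qquad \Hom(D_i,D_i)=R,\qquad \Hom(D_i,D_j)=0\quad(i\neq j).
\]
\end{defn}

By (S1), the existence of such a system depends only on the Legendrian isotopy class of $\Lambda$. We fix a system, and we assume that $\Lambda$ is real analytic and generic. Then each $\Lambda_i$ has a point near which its front is a smooth sheet that meets no other part of the front of $\Lambda$.

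\begin{defn}
A closed connected Legendrian $K\subset S^*M\setminus\Lambda$ is \textit{admissible} if there is a simple twisted sheaf $F$ with $\ms(F)=K$ and $\Hom(F,D_i)=0$ for all $i$.
\end{defn}

\begin{lemma}\label{lem:admissible}
Admissibility has the following properties.
\begin{itemize}
\item[(1)] It is invariant under Legendrian isotopy in $S^*M\setminus\Lambda$.
\item[(2)] The sheaves $\DD D_i$ are a system of virtual discs for $\Lambda^a$. The Legendrian $K$ is admissible if and only if $K^a$ is admissible for this system.
\item[(3)] The standard unknot, drawn in a small box disjoint from the front of $\Lambda$, is admissible.
\item[(4)] A Legendrian with a fish is not admissible.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Extend the isotopy to a contact isotopy supported away from $\Lambda$, and apply (S1).

(2) By (1) we may assume that $K$ is real analytic. Now apply (S3).

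(3) The front of the unknot bounds a region $\{g\leq z<f\}$. Take $F=R_{\{g\leq z<f\}}$. Each $D_i$ is constant on the box, so $\Hom(F,D_i)=0$ by \eqref{eq:lens}.

(4) This is the argument of \cite{STZ}. Suppose that $F$ is simple with $\ms(F)=K$. Restrict it to a plane slice of the fish, and consider a vertical line between the cusp and the crossing. The three regions along this line give maps of stalks $F_{\rm top}\to F_{\rm mid}\to F_{\rm bot}$. The microsupport condition at the cusp says that the composite is an isomorphism. The condition at the crossing says that the square formed by the four adjacent stalks is cartesian. So the fibre of the composite is the direct sum of the two microstalks, which is not zero. This is a contradiction.
\end{proof}

\section{Admissibility is an invariant of the surgered manifold}\label{sec:invariance}

Let $Y_\Lambda$ be the result of $(+1)$-surgery on $\Lambda$, and let $A\subset Y_\Lambda$ be the link of attaching spheres. We identify $Y_\Lambda\setminus A$ with $S^*M\setminus\Lambda$. A Legendrian isotopy in $Y_\Lambda$ may cross $A$. We first describe such a crossing in terms of fronts, and then we follow it with sheaves.

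\subsection{Handle slides}

\begin{defn}\label{def:slide}
Let $K\subset S^*M\setminus \Lambda$ be a Legendrian and let $B$ be a small box with the following properties.
\begin{itemize}
\item Over $B$, the link $\Lambda$ is the graph of $0$, and this sheet belongs to $\Lambda_i$.
\item Over $B$, the Legendrian $K$ is the graph of a function $f$ of $|x|$. This function has negative derivative for $|x|>0$, is positive at the centre, and is negative near $\p B^m$.
\end{itemize}
Let $\Lambda_i^{-\eps}$ be a small negative Reeb push-off of $\Lambda_i$, given over $B$ by $z=-\eps$. The \textit{slide} $K^\sharp$ is obtained from $K\cup\Lambda_i^{-\eps}$ by removing both sheets over a central disc and joining what remains along a round cusp edge, without crossings and inside $\{z<0\}$. See Figure~\ref{fig:slide}. A \textit{mirror slide} is the same operation with $z$ replaced by $-z$ and with a positive push-off.
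\end{defn}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.1]
\draw[dashed] (-2,0)--(2,0) node[right]{$\Lambda_i$};
\draw[thick] (-2,-1) .. controls (-1,-0.9) and (-0.7,0.5) .. (0,0.5)
  .. controls (0.7,0.5) and (1,-0.9) .. (2,-1) node[right]{$K$};
\draw[-latex] (3,-0.4)--(3.8,-0.4);
\begin{scope}[xshift=6.4cm]
\draw[dashed] (-2,0)--(2,0) node[right]{$\Lambda_i$};
\draw[thick] (-2,-0.25)--(-0.7,-0.25);
\draw[thick] (-2,-1) .. controls (-1.4,-0.9) and (-1.2,-0.25) .. (-0.7,-0.25);
\draw[thick] (2,-0.25)--(0.7,-0.25);
\draw[thick] (0.7,-0.25) .. controls (1.2,-0.25) and (1.4,-0.9) .. (2,-1) node[right]{$K^\sharp$};
\end{scope}
\end{tikzpicture}
\caption{A slide. Both fronts are rotated about the vertical axis.}\label{fig:slide}
\end{figure}

\begin{prop}\label{prop:geometry}
Suppose that $K,K'\subset S^*M\setminus\Lambda$ are Legendrian isotopic in $Y_\Lambda$. Then $K'$ is obtained from $K$ by a finite sequence of slides, mirror slides and Legendrian isotopies in $S^*M\setminus\Lambda$.
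\end{prop}

\begin{proof}
A generic isotopy $K_t$ meets $A$ at finitely many times, each time in one point. At that point the tangent spaces of $K_t$ and $A$ are transverse in the contact hyperplane, and the velocity of the isotopy is transverse to the hyperplane. It suffices to treat one such crossing, say at $t=0$ with the attaching sphere dual to $\Lambda_i$.

Choose a point of $\Lambda_i$ at which its front is a smooth sheet meeting no other part of the front of $\Lambda$. We use the handle coordinates of Section~\ref{ss:surgery}, arranged so that this point is the north pole $e$ of $\Lambda_i$ and so that \eqref{eq:upper} is a front chart near it.

\textit{Step 1: a normal form.} Take a Darboux chart around the crossing point in which $A$ is the zero section of $J^1(\R^m)$. The Lagrangian projection of $K_0$ has the form $\{x=\p h/\p y\}$, where $h(y)$ vanishes to second order at $0$. The contact flow generated by $h$, suitably cut off, fixes $A$ and turns $K_0$ into a cotangent fibre near the crossing point. After rotating $A$, we may assume that there
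\[
K_0=\{p=e,\ q\cdot e=0\}.
\]
For small $t$, the Legendrian $K_t$ is the graph of a function over $K_0$. It meets $A$ exactly when this function vanishes at the crossing point. By linear interpolation, only the sign of that value matters for the isotopy class of $K_t$ in the complement of $A$. So, up to reversing time, we may assume that
\[
K_t=\{p=e,\ q\cdot e=t\}
\]
near the crossing point, and that $K_t$ is cut off to $K_0$ further out in a rotationally symmetric way.

\textit{Step 2: the picture in $J^1(\Lambda_i)$.} Let $\theta\in[-\pi/2,\pi/2]$ be the latitude on $\Lambda_i$. By \eqref{eq:flow} and \eqref{eq:upper}, the image of $K_t$ is rotationally symmetric, with $y=\sigma\,d\theta$ and
\[
s^2\sin\theta=t,\qquad \sigma=s\cos\theta,\qquad z=2s\sin\theta,\qquad\text{where } s=|q|^{1/2}>0 .
\]
For $t=0$ this is the northward conormal of the equator. For $t>0$ it is a graph over the open northern hemisphere, and for $t<0$ it is a graph over the open southern hemisphere.

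Now apply the contact lift of the geodesic flow of $\Lambda_i$, cut off outside a neighbourhood of $\Lambda_i$. It fixes $\Lambda_i$ pointwise, and it acts on these Legendrians by
\[
(\theta,\sigma,z)\longmapsto(\theta-2\sigma,\ \sigma,\ z-\sigma^2).
\]
The conormal $K_0$ becomes the sheet $z=-\theta^2/4$ over a collar $\theta<0$ of the equator.

Let $t>0$ be small. Then $\sigma=\sqrt t\,\cos\theta/\sqrt{\sin\theta}$ is a decreasing function of $\theta$, so $\theta-2\sigma$ is increasing. Hence $K_t$ becomes the graph of a function over a disc slightly larger than the northern hemisphere. This function increases towards the pole, is positive at the pole, and is negative on the boundary of the disc.

Let $t<0$ be small, and put $w=|\sin\theta|$. Then
\[
\frac{d\sigma}{d\theta}=\tfrac12\sqrt{|t|}\,\big(w^{1/2}+w^{-3/2}\big),
\]
which increases from $\sqrt{|t|}$ to $\infty$ as $\theta$ runs from $-\pi/2$ to $0$. So $\theta-2\sigma$ has exactly one critical point, and the front of $K_t$ has exactly one cusp edge. The whole front lies in $\{z<0\}$. Its upper sheet runs just below $\Lambda_i$ from the south pole to the cusp edge. Its lower sheet is steeper, and it runs back south from the cusp edge to join $K_0$.

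\textit{Step 3: shrinking the disc.} After a small perturbation away from $\Lambda$, the front of $K_0$ misses the image of $e$ in $M$. For $t>0$, lower the function, keeping it increasing, until it is positive only on a small disc around $e$. For $t<0$, move the cusp edge north until it bounds the same disc, keeping both sheets just below $z=0$, and make the upper sheet constant outside a slightly larger disc. These are isotopies in the complement of $\Lambda$. They can be chosen so that the lower sheet for $t<0$ agrees with the graph for $t>0$ outside the larger disc. A small box around the image of $e$ is now as in Definition~\ref{def:slide}. So the passage from $t>0$ to $t<0$ is a slide.

The involution $(q,p)\mapsto(-q,p)$ of the handle reverses the signs of the Liouville form, of $t$ and of $z$. Applying it, and placing the crossing point at $-e$, we see that the passage from $t<0$ to $t>0$ is a mirror slide.
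\end{proof}

\subsection{Sliding a sheaf}

\begin{prop}\label{prop:sheaf}
If $K$ is admissible, then so is every slide and every mirror slide of $K$.
\end{prop}

\begin{proof}
A mirror slide for $(K,\Lambda)$ is a slide for $(K^a,\Lambda^a)$, in the coordinate $-z$. By Lemma~\ref{lem:admissible}(2), it suffices to treat a slide.

Keep the notation of Definition~\ref{def:slide}, and let $F$ be a sheaf showing that $K$ is admissible. Put $D=D_i$, and let $\kappa\colon D'\to D$ be the continuation morphism from its push-off $D'=D^{-\eps}$. For small $\eps$, the push-off isotopy of $\Lambda_i$ avoids $K$ and the other components of $\Lambda$. By (S1) and (S2),
\begin{equation}\label{eq:vanishing}
\Hom(F,D')=0,\qquad \Hom(D',D_j)=0\ \ (j\neq i),\qquad \Hom(D',D)=R\cdot\kappa .
\end{equation}

\textit{Step 1: a morphism to $D'$.} Let $g=\min(f,-\eps)$ and $G=F_g$. By \eqref{eq:lower} there is an exact triangle
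\[
L\to G\to F,\qquad L=R_{\{-\eps\leq z<f\}} .
\]
Since $\Hom(F,D)=\Hom(F,D')=0$, restriction to $L$ gives isomorphisms
\[
\Hom(G,D')\cong\Hom(L,D'),\qquad \Hom(G,D)\cong\Hom(L,D).
\]
By \eqref{eq:local} and \eqref{eq:lens}, the right-hand sides are $\Hom(L,R_{\{z\geq c\}})$ for $c=-\eps$ and $c=0$. The restriction of $L$ to $\{z\geq c\}$ is the constant sheaf on the relatively open subset $\{c\leq z<f\}$. This subset is contractible, because $\{f>c\}$ is a disc. Hence
\[
\Hom(L,R_{\{z\geq c\}})=\Gamma(\{c\leq z<f\};R)=R .
\]
The map induced by $\kappa$ is restriction from $c=-\eps$ to $c=0$, which is an isomorphism. Therefore there is a generator $\varphi$ of $\Hom(G,D')\cong R$, and $\kappa\varphi$ generates $\Hom(G,D)\cong R$.

\textit{Step 2: orthogonality.} Let $F'$ be the fibre of $\varphi\colon G\to D'$. By \eqref{eq:vanishing} and Step 1, composition with $\varphi$ is an isomorphism $\Hom(D',D)\to\Hom(G,D)$. So $\Hom(F',D)=0$.

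For $j\neq i$ the sheaf $D_j$ is constant on $B$. Thus $\Hom(L,D_j)=0$, and hence $\Hom(G,D_j)=0$. Together with \eqref{eq:vanishing}, this gives $\Hom(F',D_j)=0$.

\textit{Step 3: the microsupport.} Away from the closure of $\{-\eps\leq z<f\}$, the sheaves $G$ and $D'$ are simple, with disjoint microsupports $K$ and $\Lambda_i^{-\eps}$. So there $F'$ is simple with microsupport $K\cup\Lambda_i^{-\eps}$.

On $B$, compare the triangles
\[
R_{\{z\geq g\}}\to G|_B\to W_B,\qquad R_{\{z\geq-\eps\}}\to D'|_B\to W'_B .
\]
By \eqref{eq:halfspace}, $\varphi$ induces a morphism between them. Its first component lies in
\[
\Hom_B(R_{\{z\geq g\}},R_{\{z\geq-\eps\}})=R,
\]
and it is nonzero because its restriction to $L$ is nonzero. So it is a unit multiple of the restriction map. Taking fibres gives an exact triangle
\begin{equation}\label{eq:wedge}
R_{\{f\leq z<-\eps\}}\to F'|_B\to W''_B
\end{equation}
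whose last term is a constant sheaf.

The region $\{f\leq z<-\eps\}$ is a wedge with a corner along the sphere $\{f=-\eps\}$. There is a homeomorphism $\psi$, compactly supported in $B\cap\{z<0\}$, which carries this wedge onto the half-open region between the two sheets of the front of $K^\sharp$. By \eqref{eq:wedge}, the sheaf $\psi_*F'$ is simple with microsupport $K^\sharp$. Every $D_j$, including $D$, is constant on $B\cap\{z<0\}$, so $\psi_*D_j\cong D_j$. Hence $\Hom(\psi_*F',D_j)=0$ for all $j$, and $K^\sharp$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take a small box disjoint from the front of $\Lambda$. In it, draw the standard unknot $U$ and a formally isotopic Legendrian $U'$ with a fish. Suppose that $Y_\Lambda$ is overtwisted. Then $U$ is loose in $Y_\Lambda$ by Theorem~\ref{thm:CMP}, so $U$ and $U'$ are Legendrian isotopic in $Y_\Lambda$.

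The unknot $U$ is admissible by Lemma~\ref{lem:admissible}(3). By Propositions~\ref{prop:geometry} and~\ref{prop:sheaf} and Lemma~\ref{lem:admissible}(1), so is $U'$. This contradicts Lemma~\ref{lem:admissible}(4).
\end{proof}

\section{The cone Legendrian}\label{sec:cone}

\subsection{Definition of $\Lambda_c$}

Regard $N=S^m\times[-1,1]$ as a subset of $M=S^m\times\R/4\Z$, and let $z$ be the second coordinate. Fix a point $o\in S^m$ and a small coordinate disc $O$ centred at $o$. Let $\rho\colon S^m\to[0,1/4]$ be a function which equals $|x|$ on $O$ and is smooth and positive away from $o$.

We define $\Lambda_c\subset J^1(S^m)$ to be the closure of the union of the graphs of $\rho$ and $-\rho$ over $S^m\setminus\{o\}$. Near $o$ it is parametrized by
\[
(r,v)\longmapsto(x,y,z)=(rv,\ v,\ r),\qquad r\in(-\delta,\delta),\ v\in S^{m-1}.
\]
So $\Lambda_c$ is a smoothly embedded Legendrian sphere, made of two discs and a neck. Its isotopy class does not depend on the choices. By scaling $(y,z)$ it can be placed in any neighbourhood of the zero section. Using upward conormals, we regard $\Lambda_c$ as a Legendrian in $S^*(\operatorname{int}N)$, which is an open subset of both $S^*M$ and $\p T^*N$.

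\subsection{An acyclic local system}

\begin{lemma}\label{lem:acyclic}
For $m\geq2$ there is a rank one local system $\cL$ of $R$-modules on $S^{m-1}$ with $\Gamma(S^{m-1};\cL)=0$.
\end{lemma}

\begin{proof}
For $m=2$, take monodromy in $\mathbb F_4\setminus\{0,1\}$.

For $m\geq3$, glue the constant sheaves $R$ on the two hemispheres by an automorphism of the constant sheaf on the equator $S^{m-2}$. Write $\Gamma(S^{m-2};R)=R\cdot 1\oplus R\cdot\nu$, where $\nu$ is the fundamental cohomology class. There is a power $u'$ of $u$ such that $u'\nu$ has degree zero, and we glue by $1+u'\nu$. By Mayer--Vietoris, $\Gamma(S^{m-1};\cL)$ is the fibre of
\[
R\oplus R\to R\cdot1\oplus R\cdot\nu,\qquad (a,b)\mapsto(a-b)\cdot 1-b\,u'\nu .
\]
This map is an isomorphism, because $u'$ is invertible.
\end{proof}

We twist $M$ by taking
\[
M_0=(S^m\setminus\{o\})\times\R/4\Z,\qquad M_1=O\times\R/4\Z,
\]
and pulling $\cL$ back to the overlap by the map $x\mapsto x/|x|$.

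\subsection{The virtual disc}

Let $\Omega=\{-\rho\leq z<\rho\}\subset M_0$. Let $D_c$ be the twisted sheaf which is $R_\Omega$ on $M_0$ and is extended by zero to $M$.

\begin{prop}\label{prop:disc}
The twisted sheaf $D_c$ is simple, $\ms(D_c)=\Lambda_c$, and $\Hom(D_c,D_c)=R$.
\end{prop}

\begin{proof}
Extension by zero is fully faithful and $\Omega$ is contractible, so $\Hom(D_c,D_c)=\Gamma(\Omega;R)=R$. Away from the cone point $(o,0)$, the microsupport of $D_c$ consists of the two graphs, with microstalks of rank one. Microsupports are closed, so $\Lambda_c\subset\ms(D_c)$. It remains to show that there is no other microsupport over the cone point.

In the trivialization over $M_1$, the sheaf $D_c$ agrees near this point with the conic sheaf $\cL_C$ on $\R^m\times\R$. Here
\[
C=\{-|x|\leq z<|x|\}
\]
and $\cL_C$ is $\cL|_C$ extended by zero. The microsupport of a conic sheaf over the origin is the support of its Fourier--Sato transform \cite[Theorem 5.5.5]{KS}. The stalk of this transform at the covector $\xi\,dx+\zeta\,dz$ is
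\[
V(\xi,\zeta)=\Gamma_c\big(C\cap\{\xi\cdot x+\zeta z\leq0\};\ \cL\big).
\]
We compute it by first integrating over $z$. A half-open interval contributes zero, and a closed interval or a point contributes $R$.

If $\zeta\leq0$, every fibre is half-open or empty, so $V=0$.

Let $\zeta=1$, and write $x=rv$ with $r>0$ and $v\in S^{m-1}$. The fibre over $x$ is $\{-r\leq z<r,\ z\leq-r\,\xi\cdot v\}$. It is closed and nonempty exactly when $-1<\xi\cdot v\leq1$, and otherwise it is half-open or empty. Up to a shift, therefore,
\[
V(\xi,1)=\Gamma_c\big(\{v\in S^{m-1}:-1<\xi\cdot v\leq1\};\ \cL\big).
\]
If $|\xi|<1$, this is $\Gamma(S^{m-1};\cL)$, which vanishes by Lemma~\ref{lem:acyclic}. If $|\xi|>1$, the set in question is a product $S^{m-2}\times(-1,1]$, so $V$ vanishes again.

Thus the microsupport over the cone point lies in $\{|\xi|=\zeta>0\}$, which is the part of $\Lambda_c$ over that point. So $\ms(D_c)=\Lambda_c$. The rank of the microstalk is constant along this connected Legendrian, so it is one everywhere.
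\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}(a)]
Choose a point of $M\setminus N$. Let $\Lambda_\infty$ be the cosphere at this point and let $D_\infty$ be the skyscraper sheaf there. It is simple, with microsupport $\Lambda_\infty$ and endomorphisms $R$. The supports of $D_c$ and $D_\infty$ are disjoint. So $(D_c,D_\infty)$ is a system of virtual discs for $\Lambda_c\sqcup\Lambda_\infty$. By Theorem~\ref{thm:criterion}, $(+1)$-surgery on this link gives a tight contact manifold $\widetilde Y$.

The domain $T^*M$ is obtained from $T^*(M\setminus\text{ball})$ by attaching a critical handle with belt sphere $\Lambda_\infty$. Also, $M\setminus\text{ball}$ is $N$ with a $1$-handle attached. So $(+1)$-surgery on $\Lambda_\infty$ gives the boundary of $T^*N$ with a Weinstein $1$-handle attached away from $\Lambda_c$.

Hence $\widetilde Y$ is obtained by attaching a $1$-handle to the manifold $Y$ given by $(+1)$-surgery on $\Lambda_c\subset\p T^*N$. If $Y$ contained an overtwisted disc, the two feet of the handle could be moved off it, and $\widetilde Y$ would be overtwisted. So $Y$ is tight.
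\end{proof}

\section{Looseness after one handle}\label{sec:loose}

\begin{proof}[Proof of Theorem~\ref{thm:technical}(b)]
Let $S_z$ be the upward conormal of $S^m\times\{z\}$, so that $S=S_{1/2}$. As $z$ increases from $1/2$ to $1$, the sphere $S_z$ moves in $\p T^*N$ to the boundary component $S^m\times\{1\}$ of the zero section, without meeting $\Lambda_c$. Attaching a handle along this component gives $T^*(N\cup D^n)=T^*D^n$, whose boundary is the standard contact sphere. In it, $S_0$ is a conormal of a round sphere in $D^n$. So $S_0$ is isotopic to a cosphere fibre, which is the standard unknot.

Thus $\Lambda_c$ becomes the pattern $\Lambda_c\subset J^1(S^m)$ placed in a standard neighbourhood of the standard unknot. Draw the unknot with front $z=\pm\phi(x)$, where $\phi(x)=(1-|x|^2)^{3/2}$. Take $o$ to be the centre of the upper sheet. Take $\rho$ to be rotationally symmetric, and equal to a small constant $\rho_0$ outside a small disc around $o$. The front of $\Lambda_c$ is then rotationally symmetric, with four sheets
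\[
a=\phi+\rho,\qquad b=\phi-\rho,\qquad c=-\phi+\rho_0,\qquad d=-\phi-\rho_0 .
\]
The sheets $a$ and $b$ meet at the cone point on the axis. The sheets $a,c$ share one cusp edge, and $b,d$ share the other. The only crossing off the axis is between $b$ and $c$. This is the left half of Figure~\ref{fig:loose}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.05]
\draw[dotted] (0,-0.7)--(0,3);
\draw[thick] (0,2) .. controls (1,3.3) and (3,1.6) .. (4,1.6);
\draw[thick] (0,2) .. controls (1,0.7) and (3,0.3) .. (4,0.3);
\draw[thick] (0,0.6) .. controls (2,0.6) and (3,1.6) .. (4,1.6);
\draw[thick] (0,-0.3) .. controls (2,-0.3) and (3,0.3) .. (4,0.3);
\node at (1.3,2.75) {$a$};
\node at (0.85,1.55) {$b$};
\node at (0.4,0.35) {$c$};
\node at (1,-0.5) {$d$};
\draw[-latex] (4.7,1.1)--(5.6,1.1);
\begin{scope}[xshift=6.4cm]
\draw[dotted] (0,-0.7)--(0,3);
\draw[thick] (0,2) .. controls (1,3.3) and (3,1.6) .. (4,1.6);
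\draw[thick] (0,2) .. controls (1,0.7) and (3,0.3) .. (4,0.3);
\draw[thick] (0,2.35) .. controls (0.7,2.35) and (1,1.55) .. (1.9,1.45)
  .. controls (2.7,1.38) and (3.2,1.6) .. (4,1.6);
\draw[thick] (0,-0.3) .. controls (2,-0.3) and (3,0.3) .. (4,0.3);
\node at (1.3,2.75) {$a$};
\node at (1,0.85) {$b$};
\node at (2.3,1.2) {$c$};
\node at (1,-0.5) {$d$};
\end{scope}
\end{tikzpicture}
\caption{Half of a plane slice of the front of $\Lambda_c$, before and after the sheet $c$ is pushed through the cone point. The dotted line is the axis of rotation.}\label{fig:loose}
\end{figure}

In a full plane slice through the axis, the cone point is an ordinary crossing. The two halves of $b$ and the strand $c$ bound a triangle which contains no cusp and no other strand. Perform the third Reidemeister move on this triangle, symmetrically about the axis, by pushing $c$ up through the crossing.

Rotating this move gives a Legendrian isotopy of $\Lambda_c$. Off the axis, the rotated Legendrian is embedded because the slice is. On the axis, the sheets $c$ and $d$ have $y=0$, while the neck has $y\neq0$.

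After the move, $c$ lies above $b$ everywhere. Going out from the axis, it crosses $a$ once and then meets $a$ at their cusp edge. No other sheet meets the closed region between that crossing and the cusp. In polar coordinates this is a fish. Hence $\Lambda_c$ is loose.
\end{proof}

\begin{remark}
The proof of part (b) uses nothing about the dimension. The hypothesis $m\geq2$ enters the construction of the virtual disc through Lemma~\ref{lem:acyclic}, since $S^0$ carries no acyclic local system of rank one. This is consistent with Wand's theorem.
\end{remark}

\end{document}
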